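\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Af}{{\mathbb A}_{\mathrm f}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\rhobar}{\overline{\rho}}

\begin{document}

\title[Serre's uniformity and constant $2$-torsion]{Serre's uniformity question for curves with constant $2$-torsion and the equation $ax^3+by^3=cz^l$}
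\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre asked whether the mod $p$ representations of non-CM elliptic curves over $\Q$ are surjective for all $p$ beyond a fixed bound. We answer this affirmatively for the family of all curves with a point of order $2$ generating a given cubic field, provided that the field satisfies a condition at $2$ and $\infty$. The condition holds for $17/28$ of all cubic fields. Combining this with the modular method, we remove the obstruction caused by the solutions with $xy=0$ for a class of equations $ax^3+by^3=cz^l$. In particular, for infinitely many $D$ there are only finitely many coprime pairs $(x,y)$ for which $x^3+Dy^3$ is a perfect power of exponent at least $4$. All the results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Serre \cite{Se72} proved that if $E/\Q$ is an elliptic curve without complex multiplication, then $\rhobar_{E,p}:G_\Q\to\GL_2(\F_p)$ is surjective for all large primes $p$. He asked whether the bound on $p$ can be made independent of $E$. By work of Serre \cite{Se72,Se81}, Mazur \cite{Ma} and Bilu, Parent and Rebolledo \cite{BPR}, if $p>37$ and $\rhobar_{E,p}$ is not surjective, then its image lies in the normalizer of a non-split Cartan subgroup. This last case is open. It can be excluded when $p$ is large in terms of the height \cite{MW} or of the conductor \cite{Kr} of $E$. It was excluded uniformly by Darmon and Merel \cite{DM} and Lemos \cite{Le} for curves with a rational isogeny.

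The question has consequences for Diophantine equations. Bennett and Dahmen \cite{BD} attached to an irreducible binary cubic $F$ a family of Frey curves with constant $2$-torsion. They showed that $F(x,y)=z^l$ has no coprime solutions for large $l$ if an associated Thue--Mahler equation is insoluble. For a binomial $F=ax^3+by^3$ that equation is always soluble, because of the pair $(1,0)$. The corresponding curve has complex multiplication, so it would be harmless if Serre's question had a positive answer along the family. However, the curves in the family have no rational point of order $2$, and in general no rational isogeny. See \cite{CPV} for a recent study of such trivial solutions.

In this paper we answer Serre's question for a large class of families with constant $2$-torsion. Call a cubic field $K$ \emph{admissible} if either
\begin{itemize}
\item $K$ is totally real and $2\cO_K$ is not of the form $\mathfrak p^2\mathfrak q$ with $\mathfrak p\ne\mathfrak q$; or
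\item $K$ is complex and has exactly two primes above $2$.
\end{itemize}
By the local densities of Davenport and Heilbronn \cite{DH}, admissible fields make up $\frac14\cdot\frac57+\frac34\cdot\frac47=\frac{17}{28}$ of all cubic fields ordered by absolute discriminant.

\begin{thm}\label{main}
Let $K$ be an admissible cubic field. There is an effectively computable constant $A_K$ with the following property. If $E/\Q$ is a non-CM elliptic curve with a point of order $2$ whose field of definition is $K$, then $\rhobar_{E,p}$ is surjective for every prime $p>A_K$.
\end{thm}

The curves in question are $Y^2=P(X)$, where $P$ is the minimal polynomial of any generator of $K$. They have infinitely many $j$-invariants, and nothing is assumed about their reduction.

Theorem \ref{main} will be deduced from a more precise statement. For an elliptic curve $E/\Q$ of discriminant $\Delta$, let $d$ be the discriminant of the field $\Q(\sqrt\Delta)$, so that $d=1$ if $\Delta$ is a square. We consider three cases.
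\begin{enumerate}
\item[(a)] $d$ is positive and odd.
\item[(b)] $d$ is negative and even.
\item[(c)] A point of order $2$ on $E$ generates a complex cubic field $K$ in which $2$ is unramified and has two prime factors.
\end{enumerate}
Put $\delta=|d|$ in cases (a) and (b), and $\delta=|\disc K|$ in case (c).

\begin{thm}\label{explicit}
There is an absolute, effectively computable constant $C$ such that the following holds. If $E/\Q$ satisfies {\rm(a)}, {\rm(b)} or {\rm(c)} and $j(E)\notin\Z$, then $\rhobar_{E,p}$ is surjective for all primes
\begin{equation}\label{bound}
p>C\,\delta\,(\log 2\delta)^2 .
\end{equation}
\end{thm}

In cases (a) and (b) the bound depends only on the squarefree part of $\Delta$. Case (c) is the one needed for binomial cubics.

\begin{thm}\label{fermat}
Let $a,b,c$ be non-zero integers such that $ab$ is odd and $b/a$ is not a rational cube. Let $S$ be the set of primes dividing $6abc$. Suppose that all coprime integer solutions of the Thue--Mahler equation
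\begin{equation}\label{TM}
ax^3+by^3\in\Z_S^{\times}
\end{equation}
satisfy $xy=0$. Then there is a constant $A$ such that, for every prime $l>A$, all integer solutions of
\begin{equation}\label{33l}
ax^3+by^3=cz^l,\qquad \gcd(x,y)=1,
\end{equation}
satisfy $xy=0$. Moreover, only finitely many pairs $(x,y)$ occur in solutions of \eqref{33l} as $l$ runs over all integers $\ge4$.
\end{thm}

\begin{cor}\label{family}
There are infinitely many squarefree $D>1$ such that, for every sufficiently large prime $l$, the only solutions of $x^3+Dy^3=z^l$ with $\gcd(x,y)=1$ are $\pm(1,0,1)$. For each of these $D$, only finitely many coprime pairs $(x,y)$ make $x^3+Dy^3$ a perfect power of exponent at least $4$.
\end{cor}

\noindent\textbf{Remark.} We do not settle Serre's question in general. Our argument does not reach the inadmissible cubic fields, and $A_K$ depends on $K$.

\subsection{Differences from the case of a rational isogeny}
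We use Mazur's formal immersion method \cite{Ma}. The idea that auxiliary level structure produces a quotient of rank zero in the non-split Cartan case is due to Darmon and Merel \cite{DM}. Ellenberg \cite{El} used a quadratic twist of such a structure to treat $\Q$-curves. Our setting differs from theirs in three ways.
\begin{enumerate}
\item The curve $E$ gives a point with full level $2$ structure only over $\Q(E[2])$. We therefore need rank zero for the twist of a newform by a representation of $\GL_2(\F_2)\cong S_3$. This is the sign character in cases (a) and (b), and the two-dimensional representation in case (c).
\item At a cusp of a non-split Cartan curve, the first Fourier coefficient of an eigenform is a character sum. It may vanish modulo the prime $q$ at which $E$ degenerates. We therefore choose the local type of the newform at $p$ only after $q$ and the cusp are known (Lemma \ref{bessel}).
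\item This forces us to prove non-vanishing of a central value for \emph{every} relevant local type at $p$. We do so by averaging toric periods on the Hamilton quaternions, in the manner of Gross \cite{Gr} and Feigon and Whitehouse \cite{FW}.
\end{enumerate}

\section{Eigenforms and abelian varieties of rank zero}\label{secforms}

We collect here the results on modular forms that we use. Throughout, $p\ge5$ is a prime, $G=\PGL_2(\F_p)$, and $U\subset G$ is the group of upper unipotent matrices. A \emph{newform} has weight $2$ and trivial character. For a newform $f$ we write $A_f$ for the associated abelian variety over $\Q$, and $\Pi=\otimes\Pi_v$ for the associated automorphic representation. We write $\chi_d$ for the character of $\Q(\sqrt d)/\Q$.

Let $\tau$ be a non-trivial irreducible complex representation of $\GL_2(\F_2)\cong S_3$. Let $\pi$ be an irreducible complex representation of $G$ with $\dim\pi>1$. We say that $f$ has \emph{type} $(\tau,\pi)$ if $\Pi$ is unramified outside $2p$, the restriction of $\Pi_2$ to $\GL_2(\Z_2)$ contains $\tau$, and the restriction of $\Pi_p$ to $\GL_2(\Z_p)$ contains $\pi$.

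Let $B$ be the algebra of rational Hamilton quaternions, $\cO$ the Hurwitz order, and $\bG$ the algebraic group $B^\times/\Q^\times$. Let $\cU$ be the image of $\widehat\cO^\times$ in $\bG(\Af)$. Then
\begin{equation}\label{classone}
\bG(\Af)=\bG(\Q)\,\cU,\qquad \#(\bG(\Q)\cap\cU)=12 .
\end{equation}
An isomorphism $\cO\otimes\Z_p\cong M_2(\Z_p)$ gives a surjection $\cU\to G$, written $u\mapsto u_p$. Reduction modulo the maximal ideal of $\cO\otimes\Z_2$ gives a surjection $\cU\to\F_4^\times$. Thus for every character $\xi$ of $\F_4^\times$ we have an irreducible representation $\xi\otimes\pi$ of $\cU$.

\begin{thm}[Jacquet--Langlands \cite{JL}, Waldspurger \cite{Wa}]\label{wald}
Let $k\subset B$ be a quadratic field, let $\bT=k^\times/\Q^\times\subset\bG$, and let $\chi$ be a character of $\bT(\Q)\backslash\bT(\Af)$. Suppose that $\Phi:\bG(\Q)\backslash\bG(\Af)\to\C$ is $(\xi\otimes\pi)$-isotypic under right translation by $\cU$, and that
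\begin{equation}\label{period}
\int_{\bT(\Q)\backslash\bT(\Af)}\Phi(t)\chi(t)\,dt\ne0 .
\end{equation}
Then there is a newform $f$ of type $(\tau,\pi)$ with $L(f/k,\chi,1)\ne0$. If $\xi\neq1$, then $\tau$ is the sign character. If $\xi=1$, then $\tau$ is two-dimensional and $f$ does not have CM.
\end{thm}

To obtain this formulation, decompose $\Phi$ into irreducible automorphic representations. One component has non-zero period, and it is infinite-dimensional because $\dim\pi>1$. Let $\Pi$ be its Jacquet--Langlands transfer. Waldspurger's theorem gives the non-vanishing. If $\xi\ne1$, then $\Pi_2$ is supercuspidal of depth zero, so it contains the unique cuspidal representation of $\GL_2(\F_2)$, which is the sign. If $\xi=1$, then $\Pi_2$ is an unramified twist of the Steinberg representation. It then contains the two-dimensional representation, and $f$ cannot have CM. See \cite[\S56]{BH} for the local correspondence.

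\begin{thm}\label{rankzero}
Let $f$ be a newform.
\begin{enumerate}
\item[(i)] {\rm(Kato \cite[Corollary 14.3]{Kato})} If $L(f\otimes\chi_d,1)\ne0$, then the $\chi_d$-eigenspace of $A_f(\Q(\sqrt d))\otimes\Q$ is zero.
\item[(ii)] {\rm(Nekov\'a\v r \cite{Ne}, extending Bertolini--Darmon \cite{BeDa})} Suppose that $f$ does not have CM. Let $\chi$ be a cubic ring class character of an imaginary quadratic field $k$, cutting out $M/k$. If $L(f/k,\chi,1)\ne0$, then the $\chi$- and $\overline\chi$-eigenspaces of $A_f(M)\otimes\C$ are zero.
\end{enumerate}
\end{thm}

In both parts the hypothesis passes to all Galois conjugates of $f$, by Shimura's algebraicity theorem \cite{Sh} and the identity $L(f/k,\chi,s)=L(f/k,\overline\chi,s)$.

Finally, let $X$ be the compactified moduli curve of elliptic curves with a basis of the $2p$-torsion \cite{KM}. It is smooth and proper over $\Z[1/2p]$. The group $S_3\times\GL_2(\F_p)$ acts on it, transitively on the cusps. Its geometric components are indexed by $b\in(\Z/2p\Z)^\times$. Each has a standard cusp $\infty_b$, with an integral local parameter $t$ such that $t^{2p}$ is the Tate parameter. Put $\infty=\infty_1$. For a holomorphic differential $w$ on $X_\C$, let $a_1(w)$ be the coefficient of $t\cdot dt/t$ in its expansion at $\infty$.

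\begin{lem}\label{vector}
There is a non-trivial character $\psi$ of $U$ such that $a_1(uw)=\psi(u)a_1(w)$ for all $u\in U$ and all $w$. If $f$ has type $(\tau,\pi)$, then there is a holomorphic differential $w_f$ on $X_\C$ such that:
\begin{enumerate}
\item[(i)] $T_rw_f=a_r(f)w_f$ for all primes $r\nmid 2p$;
\item[(ii)] $w_f$ is a pure tensor in a copy of $\tau\otimes\pi$, and $uw_f=\psi(u)w_f$ for $u\in U$;
\item[(iii)] the expansion of $w_f$ at $\infty_b$ is $\sum_{m\ge1,\ mb\equiv1\ (2p)}a_m(f)\,t^m\,dt/t$.
\end{enumerate}
\end{lem}

\begin{proof}
Holomorphic differentials on $X_\C$ correspond to vectors of full level $2p$ in the finite parts of cuspidal representations of weight $2$. Write $\kappa_w(y)=|y|^{-1}W_w(\mathrm{diag}(y,1))$, for $y\in\Af^\times$, where $W_w$ is the Whittaker function of $w$. The expansion of $w$ at $\infty_b$ is
\[
\sum_{m\ge1}\kappa_w(mb/2p)\,t^m\,dt/t,
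\]
where $b$ is lifted to $\widehat\Z^\times$. The matrix $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ multiplies $\kappa_w(y)$ by $e(zy)$, where $e=\prod e_r$ is the standard character of $\Af$, with kernel $\widehat\Z$. This gives the first assertion, with $\psi(z)=e_p(z/2p)$.

Take $w_f$ to be a pure tensor which is spherical at every $r\nmid2p$. At such $r$, the local factor of $\kappa_{w_f}$ is supported on $\Z_r$ and takes the value $a_{r^i}(f)$ on $r^i\Z_r^\times$. Both $\tau$ and $\pi$ contain every non-trivial character of the unipotent group. So at $r\in\{2,p\}$ we may choose a vector of $\tau$, respectively $\pi$, on which this group acts by $e_r(z/2p)$. Its local factor is then supported on $\frac1{2p}(1+r\Z_r)$. It is invariant under $1+r\Z_r$, so after scaling it is the characteristic function of this set. This gives (iii).
\end{proof}

\section{Properties of the Frey curve}\label{secfrey}

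Let $a,b,S$ be as in Theorem \ref{fermat}. Put $F=ax^3+by^3$ and $K=\Q(\theta)$, where $\theta^3=b/a$. For $(x,y)\in\Q^2\setminus\{0\}$ consider
\[
E_{x,y}:\ Y^2=X^3+3abxy\,X+ab(ax^3-by^3).
\]
Up to twist this is the curve of Bennett and Dahmen \cite{BD} for the form $F$; for $a=b=1$ it goes back to \cite{DG}. Its invariants are
\begin{equation}\label{invariants}
\Delta=-432\,a^2b^2F(x,y)^2,\qquad c_4=-144\,abxy,\qquad j=\frac{6912\,ab\,x^3y^3}{F(x,y)^2}.
\end{equation}
The next two statements are special cases of results in \cite{BD}.

\begin{prop}\label{semistable}
Let $x,y$ be coprime integers and let $r\notin S$ be prime. If $r\nmid F(x,y)$, then $E_{x,y}$ has good reduction at $r$. Otherwise it has multiplicative reduction, and $v_r(j)=-2v_r(F(x,y))$.
\end{prop}

\begin{proof}
If $r\mid F(x,y)$ then $r\nmid xy$, so $r\nmid c_4$. Now use \eqref{invariants}.
\end{proof}

\begin{lem}\label{constant}
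An elliptic curve $E'/\Q$ has a point of order $2$ with field of definition $K$ if and only if it is isomorphic to some $E_{x,y}$. Suppose that such a curve has good reduction outside $S$, and that \eqref{TM} has only coprime solutions with $xy=0$. Then $j(E')=0$.
\end{lem}

\begin{proof}
The cubic defining $E_{x,y}$ is the minimal polynomial of $-ax\theta+ay\theta^2$. These numbers are exactly the non-zero elements of $K$ of trace zero, which proves the first claim. Since $j$ depends only on $(x:y)$, we have $j(E')=j(E_{x,y})$ for some coprime integers $x,y$. If $E'$ has good reduction outside $S$, then $F(x,y)\in\Z_S^\times$ by Proposition \ref{semistable}. Hence $xy=0$.
\end{proof}

\section{An effective non-vanishing theorem}\label{secnonvan}

We call an irreducible representation $\pi$ of $G$ \emph{relevant} if $\dim\pi>1$ and $\pi$ has a non-zero vector fixed by the normalizer of a non-split torus. Write $\langle\ ,\ \rangle$ for the symmetric bilinear form on $M_2(\F_p)$ with $\langle y,y\rangle=\det y$. We use the same notation on $B$, with $\nrd$ in place of $\det$. Part (iii) of the next lemma is a variant of Katz's estimate for Soto-Andrade sums \cite{Katz}.

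\begin{lem}\label{charsum}
Let $\pi$ be relevant. Let $x\in M_2(\F_p)$ be invertible of trace zero, and let $T$ be the image of $\F_p[x]^\times$ in $G$. Put
\[
J(g)=\frac1{\#T}\sum_{s\in T}\tr\pi(gs).
\]
\begin{enumerate}
\item[(i)] If $gxg^{-1}=-x$, then $J(g)=1$.
\item[(ii)] If $g\in T$, then $J(g)$ is a positive integer.
\item[(iii)] If $\langle x,gxg^{-1}\rangle\ne\pm\det x$, then $|J(g)|\le C_0\,p^{-1/2}$, where $C_0$ is an effective absolute constant.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the elements of $gT$ anticommute with $x$, so they have trace zero. The conjugacy class in $G$ of such an element is determined by its determinant modulo squares, and the two classes occur equally often in $gT$. So $J(g)$ does not depend on $T$, and we may assume that $T$ is non-split. Then $J(g)$ is the trace of $g$ on $\pi^T$. This space has dimension at most one, and it contains a non-zero vector fixed by $g$. This proves (i). It follows that $\pi^T\ne0$ for every $T$, which gives (ii).

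For (iii), lift $g$ to $\GL_2(\F_p)$ and write $g=\alpha+\beta$, where $\alpha\in\F_p[x]$ and $\beta$ anticommutes with $x$. Put $c=\det\alpha/\det g$. We have $\det g=\det\alpha+\det\beta$ and $gx=x(\alpha-\beta)$. Hence
\[
\langle x,gxg^{-1}\rangle=\frac{\langle xg,gx\rangle}{\det g}=(2c-1)\det x ,
\]
and so $c\ne0,1$. Let $I=\tr^2/\det$, a function on $G$. Since $\tr(\beta s)=0$, we have $I(gs)=cI(\alpha s)$ for $s\in T$. As $s$ runs over $T$, so does $\alpha s$.

Suppose first that $\dim\pi=p\pm1$. By the character table of $G$, there are a maximal torus $T'\subset G$, a non-trivial character $\vartheta$ of $T'$ and a fixed sign such that
\begin{equation}\label{chartable}
\tr\pi(g')=\pm\sum_{s'\in T',\ I(s')=I(g')}\vartheta(s')\qquad\text{whenever } I(g')\neq0,4 .
\end{equation}
Also $|\tr\pi(g')|\le2$ for $g'\ne1$. At most three $s\in T$ have $I(gs)\in\{0,4\}$, and $1\notin gT$. Therefore
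\begin{equation}\label{conic}
\sum_{s\in T}\tr\pi(gs)=\pm\sum_{\substack{(s,s')\in T\times T'\\ cI(s)=I(s')}}\vartheta(s')+O(1).
\end{equation}
Over $\overline\F_p$ the curve of summation is $c(z+2+z^{-1})=z'+2+z'^{-1}$. It is a double cover of the $z'$-line, branched at the roots of $(z'+1)^2-4cz'$. These roots are distinct because $c\neq0,1$, and they are non-zero. So the curve is geometrically irreducible of genus $0$, and $z'$ has two simple zeros and two simple poles on its smooth model. The Lang sheaf attached to $\vartheta$ is geometrically a non-trivial Kummer sheaf in $z'$. Its pull-back to the curve is thus geometrically non-trivial, and tamely ramified at four points. By Weil's bound \cite{De}, the sum \eqref{conic} is at most $2\sqrt p+O(1)$ in absolute value.

There remains the case $\dim\pi=p$. The Steinberg representation is not relevant, because a non-split torus is transitive on $\mathbb P^1(\F_p)$. So $\pi$ is its twist by $\eta\circ\det$, where $\eta$ is the quadratic character. Formula \eqref{chartable} then holds for $\pi\oplus(\eta\circ\det)$, with $T'$ split and $\vartheta$ quadratic. Since $\sum_{s\in T}\eta(\det gs)=0$, the same argument applies.
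\end{proof}

To each of the three cases of the introduction we attach a positive integer $n$, the field $k=\Q(\sqrt{-n})$, a ring class character $\chi$ of $k$, and a character $\xi$ of $\F_4^\times$.
\begin{enumerate}
\item[(a)] Take $n=d$, $\chi=\chi_d\circ\mathrm{Norm}_{k/\Q}$ and $\xi\ne1$.
\item[(b)] Take $n=-d/4$, $\chi=1$ and $\xi\neq1$.
\item[(c)] Take $n=-\disc K$ and $\xi=1$. Let $\chi$ be a cubic character cutting out the Galois closure of $K$ over $k$.
\end{enumerate}

\begin{thm}\label{nonvan}
There is an effective absolute constant $C$ such that the following holds in each of the three cases. If $p$ satisfies \eqref{bound} and $\pi$ is relevant, then there is a newform $f$ of type $(\tau,\pi)$ with $L(f/k,\chi,1)\ne0$. In cases {\rm(a)} and {\rm(b)}, $\tau$ is the sign character. In case {\rm(c)}, $\tau$ is two-dimensional and $f$ does not have CM.
\end{thm}

\begin{proof}
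In cases (a) and (b), $n$ is squarefree and $n\equiv1,2\pmod4$. In case (c), $n$ is odd and $2$ is inert in $k$, so $n\equiv3\pmod 8$. By Gauss's theorem, $n$ is a sum of three squares with no common factor. This gives a primitive pure quaternion $x\in\cO$ with $x^2=-n$, and we identify $k$ with $\Q(x)$. Put $R=k\cap\cO$ and $\cU_\bT=\bT(\Af)\cap\cU$. Then $\bT(\Q)\backslash\bT(\Af)/\cU_\bT=\Pic R$.

We claim that $\chi$ and $\xi$ are trivial on $\cU_\bT$. In cases (a) and (b), the order $R=\Z[x]$ is maximal and $\chi$ is unramified; in case (a) it cuts out the genus extension $k(\sqrt d)=k(\sqrt{-1})$. Since $2$ ramifies in $k$, the group $\cU_\bT$ maps to $\F_2^\times\subset\F_4^\times$. In case (c), the order $R=\Z[(1+x)/2]$ has discriminant $\disc K$, and $\chi$ factors through $\Pic R$ by Hasse's theorem \cite{Ha}. This proves the claim.

We may assume that $p>2n$. Then $\cU_\bT$ surjects onto the torus $T\subset G$ attached to $x\bmod p$. Define $\phi(u)=\xi(u)\tr\pi(u_p)$ for $u\in\cU$, and extend $\phi$ by zero to $\bG(\Af)$. Put
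\[
\Theta(g,g')=\sum_{b\in\bG(\Q)}\phi(g^{-1}bg').
\]
For fixed $g$, the function $\Theta(g,\cdot)$ is left $\bG(\Q)$-invariant and $(\xi\otimes\pi)$-isotypic. By Theorem \ref{wald}, it suffices to prove that
\[
\Sigma=\iint\Theta(t,t')\,\chi(t)^{-1}\chi(t')\,dt\,dt'\neq0 .
\]
Here both integrals are over $\bT(\Q)\backslash\bT(\Af)$, and each $\cU_\bT$-orbit has mass $1$. Let $t_1,\dots,t_h$ represent $\Pic R$. Averaging over $\cU_\bT$ gives
\begin{equation}\label{geometric}
\Sigma=\sum_{i,j=1}^h\chi(t_i)^{-1}\chi(t_j)\sum_{\substack{b\in\bG(\Q)\\ u=t_i^{-1}bt_j\in\cU}}\xi(u)J(u_p).
\end{equation}
By \eqref{classone}, each inner sum has $12$ terms. We divide the terms into three groups.

\smallskip
\noindent\emph{Terms with $bxb^{-1}=x$.} Here $b\in\bT(\Q)$, so $i=j$ and $u\in\cU_\bT$. By Lemma \ref{charsum}(ii) every such term is a positive integer. Taking $b=1$ shows that their total is at least $h$.

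\smallskip
\noindent\emph{Terms with $bxb^{-1}=-x$.} We show that their total is non-negative. Such a $b$ inverts $\bT$, so $u=(t_it_j)^{-1}b$. This element anticommutes with $x$ and has order $2$. Hence $\xi(u)=1$, and $J(u_p)=1$ by Lemma \ref{charsum}(i). Suppose that there is at least one such term, say $u_0=t_0^{-1}b_0$ with $t_0\in\bT(\Af)$. Then a pair $(i,j)$ occurs exactly when $t_it_j=t_0$ in $\Pic R$, and it occurs $\nu=\#(\bT(\Q)\cap\cU)$ times. The total is therefore
\[
\nu\,\chi(t_0)^{-1}\sum_{j=1}^h\chi(t_j)^2 .
\]
This equals $0$ in case (c) and $\nu h$ in case (b). In case (a) it is enough to check that $\chi(t_0)=1$. Choose lifts $t_0\in\widehat k^\times$, $b_0\in B^\times$ and $u_0\in\widehat\cO^\times$ with $b_0=t_0u_0$. Since $\nrd b_0$ is a positive rational number,
\[
\chi(t_0)=\chi_d(\nrd u_0)=\prod_{r\mid d}\left(\frac{\nrd u_{0,r}}{r}\right).
\]
For $r\mid d$, the anticommuting elements $x$ and $u_{0,r}$ present the split algebra $B\otimes\Q_r$ as $(-d,-\nrd u_{0,r})$. As $r$ is odd and divides $d$ exactly once, $-\nrd u_{0,r}$ is a square modulo $r$. Thus $\chi(t_0)=\left(\frac{-1}{d}\right)=1$, because $d$ is positive and $d\equiv1\pmod4$.

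\smallskip
\noindent\emph{The remaining terms.} Since $t_i$ and $t_j$ commute with $x$, we have
\[
\langle x,uxu^{-1}\rangle=\langle x,bxb^{-1}\rangle .
\]
The left side lies in $\widehat\Z$, because pure Hurwitz quaternions have integer coordinates. The right side is rational. So both sides equal an integer, which has absolute value less than $n$ by the Cauchy--Schwarz inequality. As $p>2n$, this integer is not congruent to $\pm n$ modulo $p$. Hence Lemma \ref{charsum}(iii) applies to $u_p$.

\smallskip
Altogether, $\operatorname{Re}\Sigma\ge h-12C_0h^2p^{-1/2}$. The discriminant of $R$ is $-n$ or $-4n$, so the class number formula gives $h\ll\sqrt n\log 2n$, with an effective constant. Since $n\le\delta$, we conclude that $\Sigma\ne0$ when the constant in \eqref{bound} is large enough.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{explicit}}\label{secproof}

We begin with the lemma that selects the local type. Let $q$ be a prime. Fix an isomorphism $\C\cong\overline\Q_q$, and let $v$ be the valuation with $v(q)=1$. With $\psi$ as in Lemma \ref{vector}, put
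\[
e_\psi=\frac1p\sum_{u\in U}\psi(u)^{-1}u\in\C[G].
\]

\begin{lem}\label{bessel}
Let $N\subset G$ be the normalizer of a non-split torus, and suppose that $q\nmid p(p^2-1)$. Then there is a relevant $\pi$ for which
\[
\beta_\pi=\sum_{g\in N}\tr\pi(ge_\psi)
\]
is a $v$-adic unit.
\end{lem}

\begin{proof}
For every irreducible $\pi$, the number $\beta_\pi$ is $v$-integral. Since $N\cap U=1$, the character of the regular representation gives
\[
\sum_\pi(\dim\pi)\,\beta_\pi=\frac{\#G}{p}=p^2-1 .
\]
So some $\beta_\pi$ is a unit. For this $\pi$, neither $\pi(e_\psi)$ nor $\sum_{g\in N}\pi(g)$ vanishes. Thus $\dim\pi>1$ and $\pi^N\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Take $C$ as in Theorem \ref{nonvan}, and large enough that \eqref{bound} forces $p>37$. Suppose that $\rhobar_{E,p}$ is not surjective. As $j(E)\notin\Z$, the curve $E$ does not have CM. So the image of $\rhobar_{E,p}$ lies in the normalizer of a non-split Cartan subgroup.

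Let $q$ be a prime with $v_q(j(E))<0$. Over $\Q_q$, the curve $E$ is a twist of a Tate curve by a character of order at most $2$. The image of $\rhobar_{E,p}$ has order prime to $p$, so $p\mid v_q(j(E))$. For $\sigma$ in a decomposition group at $q$, the matrix $\rhobar_{E,p}(\sigma)^2$ lies in the Cartan subgroup. Its eigenvalues are $1$ and $\epsilon_p(\sigma)^2$, where $\epsilon_p$ is the mod $p$ cyclotomic character. An element of a non-split Cartan subgroup with an eigenvalue in $\F_p$ is scalar, so $\epsilon_p(\sigma)^2=1$. We recover the known fact \cite{Le} that $q\ne p$ and $q\equiv\pm1\pmod p$. In particular $q\ge2p-1$, and so $q\nmid 2p(p^2-1)$.

A basis of $E[2p]$ defines a point $P\in X(\overline\Q)$, which reduces at $v$ to a cusp. We choose the basis so that this cusp is $\infty$. Then
\begin{equation}\label{parameter}
v(t(P))=-\frac{v_q(j(E))}{2p}\ge\frac12,\qquad t(P)\ne0 .
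\end{equation}
In this basis, the image of $\rhobar_{E,p}$ lies in the normalizer $\widetilde N$ of a non-split Cartan subgroup of $\GL_2(\F_p)$. Let $N$ be its image in $G$. Choose $\pi$ by Lemma \ref{bessel}, then $f$ by Theorem \ref{nonvan}, and then $w_f$ by Lemma \ref{vector}. Put
\[
\omega=\sum_{g\in N}g\,w_f .
\]

We first compute the expansion of $\omega$. By Lemma \ref{vector}(iii) and the $q$-expansion principle, $w_f$ extends to the smooth model of $X$ over the valuation ring of $v$. The group $\GL_2(\F_p)$ acts on this model, so $\omega$ extends too. The $G$-span of $w_f$ is a copy of $\pi$, in which $\psi$ occurs exactly once. We have $a_1\circ e_\psi=a_1$ and $a_1(w_f)=1$. So $e_\psi$ acts on this span as the projector $w\mapsto a_1(w)w_f$. Hence $a_1(gw_f)=\tr\pi(ge_\psi)$, and $a_1(\omega)=\beta_\pi$. Thus at $\infty$ we have
\begin{equation}\label{expansion}
\omega=\sum_{m\ge1}c_mt^m\,\frac{dt}t,\qquad v(c_m)\ge0,\quad v(c_1)=0 .
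\end{equation}

Next we produce a torsion point. The curve $Y=X/\widetilde N$ is geometrically connected over $\Q$, because $\det\widetilde N=\F_p^\times$. The group $S_3$ acts on $Y$ over $\Q$, and $\omega$ descends to $Y$. Let $A$ be the largest quotient of the Jacobian of $Y$ that is killed by both
\begin{itemize}
\item the annihilator of $f$ in $\Z[T_r: r\nmid 2p]$, and
\item the annihilator of $\tau$ in $\Z[S_3]$.
\end{itemize}
These two ideals kill $\omega$, so $\omega$ is the pull-back of an invariant differential on $A$. By the Eichler--Shimura relation and Faltings' isogeny theorem, $A$ is isogenous over $\Q$ to a power of $A_f$.

Let $Q\in A(\overline\Q)\otimes\Q$ be the image of the divisor $(P)-(\infty)$. An element $\sigma\in G_\Q$ acts on the image of $P$ in $Y$ through $\rhobar_{E,2}(\sigma)\in S_3$. Differences of cusps are torsion, by the Manin--Drinfeld theorem. Hence $\sigma$ acts on $Q$ through $\rhobar_{E,2}(\sigma)$ as well. We claim that $Q=0$.

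In cases (a) and (b), the group $S_3$ acts on $A$ by the sign character. The sign of $\rhobar_{E,2}$ is $\chi_d$, so $\sigma Q=\chi_d(\sigma)Q$. We also have
\[
L(f/k,\chi,s)=
\begin{cases}
L(f\otimes\chi_d,s)\,L(f\otimes\chi_{-4},s)&\text{in case (a)},\\
L(f\otimes\chi_d,s)\,L(f,s)&\text{in case (b)}.
\end{cases}
\]
So $L(f\otimes\chi_d,1)\ne0$, and $Q=0$ by Theorem \ref{rankzero}(i).

In case (c), put $M=\Q(E[2])$, so that $Q\in A(M)\otimes\Q$. A $3$-cycle $\gamma$ satisfies $1+\gamma+\gamma^2=0$ on $A$. Hence the trace of $Q$ from $M$ to $k$ is zero, which means that $Q$ lies in the sum of the $\chi$- and $\overline\chi$-eigenspaces. Now $Q=0$ by Theorem \ref{rankzero}(ii).

Thus $(P)-(\infty)$ has torsion image in $A$. The $q$-adic logarithm attached to an invariant differential kills torsion, so $\int_\infty^P\omega=0$. On the other hand, $P$ and $\infty$ lie in the same residue disc, so this integral can be computed term by term \cite{Co}:
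\[
\int_\infty^P\omega=\sum_{m\ge1}\frac{c_m}{m}\,t(P)^m .
\]
Since $q\ge5$, we have $(m-1)/2>v(m)$ for all $m\ge2$. By \eqref{parameter} and \eqref{expansion}, the first term is non-zero and has strictly smaller valuation than all the others. So the integral is non-zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be as in the statement. Then $\Q(\sqrt\Delta)=\Q(\sqrt{\disc K})$. This field is ramified at $2$ exactly when $2\cO_K=\mathfrak p^2\mathfrak q$ with $\mathfrak p\ne\mathfrak q$. So if $K$ is totally real we are in case (a). If $K$ is complex we are in case (b) or (c), according as $2$ is ramified or not. In every case $\delta\le|\disc K|$. Hence Theorem \ref{explicit} deals with all $E$ for which $j(E)\notin\Z$.

Suppose that $j(E)\in\Z$. A Legendre parameter $\lambda$ of $E$ lies in the Galois closure $M$ of $K$. The formula
\[
j(E)=\frac{256(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}
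\]
shows that $\lambda$ and $1-\lambda$ are units of $\cO_M[1/2]$. By the effective finiteness theorem for the unit equation \cite{Gy}, $j(E)$ lies in a finite computable set depending only on $K$. For $p\ge5$, surjectivity of $\rhobar_{E,p}$ is unaffected by quadratic twists. It remains to apply the effective form \cite{Kr} of Serre's theorem to one curve for each non-CM $j$-invariant in this set.
\end{proof}

\section{Binomial cubics and the proof of Theorem \ref{fermat}}\label{secfermat}

We keep the notation of Section \ref{secfrey}. Since $b/a$ is a $2$-adic unit, the polynomial $X^3-b/a$ reduces modulo $2$ to $(X+1)(X^2+X+1)$. So every curve $E_{x,y}$ falls under case (c), with the same field $K$. The comparison of $2$-torsion in the following proof is the argument of Bennett and Dahmen \cite{BD}.

\begin{proof}[Proof of Theorem \ref{fermat}]
Let $l\notin S$ be a prime, large in terms of $a,b,c$. Suppose that $(x,y,z)$ solves \eqref{33l} with $xy\ne0$, and put $E=E_{x,y}$. By hypothesis $z$ has a prime factor outside $S$, so $j(E)\notin\Z$ by Proposition \ref{semistable}. By Theorem \ref{explicit}, the representation $\rhobar_{E,l}$ is surjective.

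At every prime outside $S$, the curve $E$ is semistable and the valuation of its minimal discriminant is divisible by $l$. By modularity \cite{BCDT} and level lowering \cite{Ri}, $\rhobar_{E,l}$ arises from a newform $g$ of level dividing $\prod_{r\in S}r^8$. There are finitely many such $g$. There is a prime $\mathfrak l\mid l$ of the coefficient field of $g$ such that, for primes $r\notin S\cup\{l\}$,
\begin{equation}\label{congruence}
a_r(g)\equiv
\begin{cases}
a_r(E)&\text{if } r\nmid z,\\
\pm(r+1)&\text{if } r\mid z
\end{cases}
\pmod{\mathfrak l}.
\end{equation}
If $g$ is not rational, fix $r\notin S$ with $a_r(g)\notin\Z$. The right side of \eqref{congruence} is an integer of absolute value at most $r+1$, so $l$ is bounded. We may therefore assume that $g$ corresponds to an elliptic curve $E'/\Q$ with good reduction outside $S$.

The representation $\rhobar_{E,2}$ is irreducible and depends only on $K$. Suppose that $\rhobar_{E',2}$ is not isomorphic to it. Both have trivial determinant. By the theorems of Brauer--Nesbitt and Chebotarev, their traces differ at some prime $r\notin S$, which depends only on $E'$ and $K$. If $r\nmid z$, the two sides of \eqref{congruence} are integers of different parity. If $r\mid z$, they are different by the Hasse bound. In both cases $l$ is bounded.

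So for large $l$ we have $E'[2]\cong E[2]$. By Lemma \ref{constant}, $j(E')=0$, and $E'$ has complex multiplication. Then $\rhobar_{E',l}$ is not surjective. This contradicts $\rhobar_{E',l}\cong\rhobar_{E,l}$, and proves the first assertion.

Every integer $\ge4$ is divisible by $4$, $6$, $9$ or a prime $\ge5$. So the second assertion reduces to finitely many exponents $l\ge4$. For each of these we have $\frac13+\frac13+\frac1l<1$, and \eqref{33l} has finitely many solutions by the theorem of Darmon and Granville \cite[Theorem 2]{DG}.
\end{proof}

It remains to construct the integers $D$ of Corollary \ref{family}. Let $\zeta$ be a primitive cube root of unity. For a prime $\varpi\nmid3$ of $\Z[\zeta]$, define $\ind_\varpi(\alpha)\in\F_3$ by $\left(\frac{\alpha}{\varpi}\right)_3=\zeta^{\ind_\varpi(\alpha)}$. We choose distinct split primes $r_i=\varpi_i\overline\varpi_i$, for $1\le i\le 4$, with $\varpi_i$ primary, such that:
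\begin{enumerate}
\item[(1)] $\zeta$, and $\varpi_j$ and $\overline\varpi_j$ for $j<i$, are cubes modulo $\varpi_i$;
\item[(2)] $\ind_{\varpi_i}(5)=1$;
\item[(3)] $(\ind_{\varpi_i}(2),\ind_{\varpi_i}(3))$ is $(1,0)$, $(-1,0)$, $(0,1)$, $(0,-1)$ for $i=1,2,3,4$ respectively.
\end{enumerate}
The numbers $\zeta,2,3,5,\varpi_j,\overline\varpi_j$ are independent modulo cubes in $\Q(\zeta)^\times$. So Kummer theory and Chebotarev's theorem give infinitely many choices at each step. Cubic reciprocity and complex conjugation show that $\overline\varpi_i$ is a cube modulo $\varpi_i$. Together with (1), they show that each of the eight primes $\varpi_i,\overline\varpi_i$ is a cube modulo each of the others. Modulo each of the eight, all units of $\Z[\zeta]$ are cubes and $5$ is not. Put
\[
D=5\,r_1r_2r_3r_4 .
\]
The next lemma uses the classical descent of Sylvester; see \cite{Sel}.

\begin{lem}\label{descent}
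Let $m=D$ or $D^2$. The equation $\alpha^3+\beta^3+m\gamma^3=0$ has no solution in $\Z[\zeta]$ with $\gamma\ne0$.
\end{lem}

\begin{proof}
Any such solution has $\alpha\beta\ne0$, as $m$ is not a cube. Take one with $|\alpha\beta\gamma|$ minimal. Since $m$ is cube-free in $\Z[\zeta]$, the elements $\alpha$ and $\beta$ are coprime. The three numbers
\[
\alpha+\beta,\qquad \zeta\alpha+\zeta^2\beta,\qquad \zeta^2\alpha+\zeta\beta
\]
have sum $0$ and product $-m\gamma^3$. Their greatest common divisor $\kappa$ divides $\gamma$, and after division by $\kappa$ they are pairwise coprime. We obtain
\[
m_1\alpha_1^3+m_2\alpha_2^3+m_3\alpha_3^3=0,\qquad m_1m_2m_3=\pm m,\qquad |\alpha_1\alpha_2\alpha_3|=|\gamma/\kappa|,
\]
with pairwise coprime terms. Say $5\mid m_3$.

Suppose that one of the eight primes divides $m_1$. Modulo that prime, $m_2$ is a cube and $m_3$ is not, which contradicts the equation. So $m_1$ is a unit, and likewise $m_2$. Reducing modulo $5$, and using that $\zeta$ is not a cube in $\F_{25}$, we get $m_2=\pm m_1$. Then $m_3=\pm mm_1$, because $m_1^3=\pm1$. Dividing by $m_1$ gives a new solution $(\alpha_1,\pm\alpha_2,\pm\alpha_3)$. By minimality $\alpha$ and $\beta$ are units. Then $|m\gamma^3|\le2$, which is absurd.
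\end{proof}

\begin{proof}[Proof of Corollary \ref{family}]
We verify the hypothesis of Theorem \ref{fermat} for $(a,b,c)=(1,D,1)$. Suppose that $x,y$ are coprime and
\[
x^3+Dy^3=\pm2^{s}\,3^{s'}\,5^{e_0}\,r_1^{e_1}r_2^{e_2}r_3^{e_3}r_4^{e_4}.
\]
As $D$ is squarefree, each $e_i$ is $1$ or $0$, according as the corresponding prime divides $x$ or not. For $1\le i\le4$, the number $(x^3+Dy^3)/D^{e_i}$ is a unit at $r_i$, congruent to $x^3$ or to $y^3$. So its index modulo $\varpi_i$ vanishes. By (1)--(3), this says that
\[
(e_1,e_2,e_3,e_4)\equiv(e_0+s,\ e_0-s,\ e_0+s',\ e_0-s')\pmod 3 .
\]
The $e_i$ take at most two values. Hence $3\mid s$, $3\mid s'$, and all the $e_i$ are equal.

If they are all $0$, then $x^3+Dy^3$ is a cube, and Lemma \ref{descent} gives $y=0$. If they are all $1$, then $x=Dx'$ and $y^3+D^2x'^3$ is a cube, and Lemma \ref{descent} gives $x=0$. So Theorem \ref{fermat} applies. Finally, $x=0$ gives no solution of $x^3+Dy^3=z^l$, because $D>1$ is squarefree.
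\end{proof}

\end{document}
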